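\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Con}{Open Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Sweep}{\mathrm{Sweep}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\res}{\mathbin{\llcorner}}
\def\ep{\varepsilon}
\def\p{\partial}
\def\om{\omega}
\def\la{\lambda}

\begin{document}

\title{Infinite Minmax Hierarchies and Minimal Surfaces\\ in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We realize an infinite minmax hierarchy for the area of surfaces in any closed Riemannian manifold $M^m$, $m\ge3$. Its widths are those of the mod 2 volume spectrum and grow like $k^{(m-2)/m}$. We prove that twice each width is a limit of areas of closed branched minimal surfaces. As a consequence, every metric has at least two geometrically distinct closed branched minimal surfaces. A generic metric in any conformal class has infinitely many, and their union is dense. Using a recent Weyl law of Wu, we show that generically some sequence of them is equidistributed. Whether there are infinitely many for every metric is left open.}

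\medskip

\noindent{\bf Math. Class. 49Q05, 53A10, 58E12, 49Q15}

\section{Introduction}

The whole spectrum of the Laplacian on a closed manifold can be read from one cohomology class. The projective space of $W^{1,2}$ has cohomology ring $\Z_2[\la]$, and the $(k+1)$-th eigenvalue is the minmax of the Rayleigh quotient over the families on which $\la^k\ne0$. This sequence of problems never stops, each of its levels is a critical value, and the growth of the levels is known.

In \cite{Riv1} Rivi\`ere introduced {\it minmax hierarchies} in order to obtain a similar picture for the area of surfaces in a closed manifold $M^m$. Each level is built from the critical set of the previous one. Theorem IV.1 of that paper states that the widths increase strictly and are realized by parametrized stationary varifolds. It assumes that the critical sets are smooth compact manifolds and that almost optimal families come close to them, and it needs the next class of sweep-outs to be non empty. Two levels are constructed in $S^3$. The existence of an infinite hierarchy, its sub-linear growth and the existence of infinitely many minimal surfaces are raised there as questions.

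The analysis of the underlying {\it viscosity method} \cite{Riv2} has since been developed, with regularity, multiplicity one and index bounds \cite{PR1,PR2,Riv3,Pig}. The difficulty of finding sweep-outs remained. Pigati and Rivi\`ere ask in \cite{PR2} how Gromov's volume spectrum could be adapted to this method. The purpose of the present work is to do so, in every closed manifold.

\medskip

Throughout, $M^m$ is closed and connected and $m\ge3$. A {\it minimal surface} is a weakly conformal harmonic map from a closed Riemann surface into $M^m$ which is non constant on each component. It may be disconnected, branched or multiply covered. Its {\it genus} is the largest genus of a component. Two connected minimal surfaces are {\it geometrically distinct} if their images differ.

For $m=3$ there are always infinitely many \cite{MN,So1}, and they are generically dense \cite{IMN} and equidistributed \cite{MNS}. Much less is known for $m\ge4$. A minimal surface exists if $M^m$ is not aspherical \cite{SU}, or if it contains an incompressible surface \cite{SY}. Cheng and Zhou \cite{CZ} have recently proved that every closed manifold of dimension 4 or 5 contains one. As far as we know, the existence of a single minimal surface in an arbitrary closed manifold was open for $m\ge6$.

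\medskip

We replace the recursive definition of \cite{Riv1} by the cup powers of one class of degree $m-2$ on the space of mod 2 two-dimensional cycles. The resulting widths $\om_k(g)$ are recalled in section II. They are defined for all $k$ and are comparable to $k^{(m-2)/m}$ \cite{Gro,Gut}. Our main result realizes them, up to an arbitrarily small error, with no hypothesis on the metric.

\begin{Th}
\label{th-main}
Let $g$ be a smooth metric on $M^m$, let $k\ge1$ and $\ep>0$. There exist an integer $\gamma$ and a function $W$ on the space of smooth metrics such that
\begin{itemize}
\item[i)] $\om_k(g')\le W(g')$ for every $g'$, and $W(g)\le\om_k(g)+\ep$;
\item[ii)] $W(g')\le c\,W(g'')$ whenever $g'\le c\,g''$;
\item[iii)] for every $g'$ there is a $g'$-minimal surface of genus at most $\gamma$ and of area $2\,W(g')$.\hfill$\Box$
\end{itemize}
\end{Th}

The factor 2 appears because we pass to orientation covers. We make no claim on the Morse index. The theorem has the following consequences.

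\begin{Th}
\label{th-two}
Every $(M^m,g)$ contains at least two geometrically distinct connected minimal surfaces. If it contains only finitely many, then each $2\,\om_k(g)$ is the area of a minimal surface, $\om_k(g)<\om_{k+1}(g)$ for all $k$, and there are two connected minimal surfaces whose areas have an irrational ratio.\hfill$\Box$
\end{Th}

\begin{Th}
\label{th-generic}
Let $\mathcal R$ be the space of all smooth metrics on $M^m$, or any one conformal class, with the $C^\infty$ topology. For $g$ in a residual subset of $\mathcal R$ the following holds.
\begin{itemize}
\item[i)] The union of the minimal surfaces is dense in $M^m$. In particular infinitely many of them are geometrically distinct.
\item[ii)] There is a sequence of minimal surfaces $S_i$ such that for all $f\in C^0(M^m)$
\[
\lim_{i\to\infty}\frac1{\Area(S_i)}\int_{S_i}f=\frac1{\mathrm{Vol}(M^m,g)}\int_{M^m}f\ dvol_g\quad.
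\]
\end{itemize}
\hfill$\Box$
\end{Th}

Part ii) uses the Weyl law in higher codimension from the recent preprint of Wu \cite{Wu}. Nothing else in the paper depends on it.

\medskip

The proof of theorem~\ref{th-main} has two parts. In section III we show that the sublevel sets of the area, in the space of maps from a fixed surface, have the same homotopy groups as long as no minimal surface has its area between the levels. This remains true if the maps are required to be constant on given subsets, because such a constraint can be restored by attaching curves, which have no area. In section IV we approximate an arbitrary sweep-out by one that lies, on each simplex of the parameter space, in such a constrained space. The surface changes from one simplex to the next, but only inside subsets on which the map is constant. The sweep-out can then be pushed down simplex by simplex. The applications are in section V.

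The localization of families in small balls is an idea of Almgren \cite{Alm}, and our use of it is close to that of Guth and Liokumovich \cite{GL}. The perturbation of the metric follows \cite{IMN,MNS}. Song \cite{So2} observed that density does not need the full Weyl law, and this was used for geodesic nets in \cite{LS}. Our version of that step is modeled on the spectral gap arguments of Reeb dynamics \cite{Hut}. We use no bumpy metric theorem: it is replaced by a Sard type statement proved in the appendix.

\section{The Hierarchy of Cup Powers.}

\subsection{Sweep-outs and widths.}

All chains and cohomology groups have coefficients in $\Z_2$. We write $\M$ for the mass, $\|T\|$ for the mass measure and $\mathcal F$ for the flat norm. Let $\mathcal Z(M)$ be the component of $0$ in the space of 2-cycles of finite mass, with the flat topology. By \cite{Alm}, $\mathcal Z(S^m)$ is a $K(\Z_2,m-2)$. Let $q:M^m\to S^m$ be a smooth map of degree one which is constant outside a coordinate ball. Pulling back the fundamental class of $\mathcal Z(S^m)$ by $q_\#$ gives
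\[
\la\in H^{m-2}(\mathcal Z(M),\Z_2)\quad,
\]
which does not depend on the ball. We denote by $\Sweep_k$ the set of continuous maps $\Psi$ from a finite polyhedron $X$ into $\mathcal Z(M)$ which have bounded mass and satisfy
\[
\Psi^*\la^k\ne0\qquad\mbox{and}\qquad\lim_{r\to0}\ \sup_{x\in X,\,z\in M}\|\Psi(x)\|(B_r(z))=0\quad.
\]
The second condition is called {\it no concentration of mass}. The widths are
\[
\om_k(g):=\inf_{\Psi\in\Sweep_k}\ \sup_{x\in X}\M_g(\Psi(x))\quad.
\]
These are the definitions of \cite{LMN,Wu}. We shall use three known facts.

\begin{itemize}
\item[(F1)] (\cite{Alm}, \cite[section 2]{GL}) For each $D$ there is $\nu>0$ such that two continuous families of cycles of bounded mass, on a polyhedron of dimension at most $D$, are homotopic if their flat distance is everywhere less than $\nu$.
\item[(F2)] (\cite{Gro,Gut}) $\om_k(g)\le C(g)\,k^{(m-2)/m}$.
\item[(F3)] (\cite[theorem 1.1]{Wu}) $k^{-(m-2)/m}\,\om_k(g)\to a_m\,\mathrm{Vol}(M^m,g)^{2/m}$, where $a_m>0$ depends only on $m$.
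\end{itemize}

\begin{Lm}
\label{lm-vanish}
For every ball $B\subset M^m$ there is $\delta_B>0$ such that $\Psi^*\la=0$ for every continuous family satisfying $\|\Psi(x)\|(B)\le\delta_B$ for all $x$. In particular $\om_1(g)>0$.\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-vanish}.} Take $q$ constant outside $B$. Then $q_\#\Psi$ has mass at most $C\delta_B$. By (F1) it is null-homotopic on the $(m-2)$-skeleton of $X$, and restriction to this skeleton is injective on $H^{m-2}$.\hfill$\Box$

\subsection{Compactness of minimal surfaces of bounded genus.}

\begin{Prop}
\label{pr-compact}
Let $g_i\to g$ in $C^\infty$ and let $S_i$ be $g_i$-minimal surfaces of genus at most $\gamma$ and of bounded area. Along a subsequence, their area measures on $M^m$ converge weakly to the area measure of a $g$-minimal surface of genus at most $\gamma$.\hfill$\Box$
\end{Prop}
\noindent{\bf Proof of proposition~\ref{pr-compact}.} The monotonicity formula bounds the number of components. For a fixed metric the statement is then the bubble tree convergence of harmonic maps from possibly degenerating Riemann surfaces, in which the necks carry no energy because the maps are conformal \cite{CT,Zhu}.

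In general, pass to a subsequence converging so fast that there is a smooth family of metrics $g(s)$, $s\in S^1$, with $g(0)=g$ and $g(s)=g_i$ for $s$ near $1/i$. The slices $s=1/i$ are totally geodesic in the fixed manifold $(M^m\times S^1,g(s)+ds^2)$, so the $S_i$ are minimal there. Their limit is minimal in $M^m\times S^1$ and lies in the slice $s=0$. It is therefore $g$-minimal.\hfill$\Box$

\section{Deformation of Sublevel Sets by the Viscosity Method.}

\subsection{Relative minmax for immersions.}

Let $S$ be a closed surface, possibly disconnected or non orientable, and let $\hat M$ be a closed Riemannian manifold. Let $\mathfrak M$ be the space of $W^{2,4}$ immersions of $S$ into $\hat M$, with the Finsler norm
\[
\|\vec w\|_{\vec\Phi}:=\|\vec w\|_{L^\infty}+\|\nabla\vec w\|_{L^\infty}+\|\nabla^2\vec w\|_{L^4}
\]
computed in the induced metric. Denote
\[
F(\vec\Phi):=\int_S|\vec{\mathbb I}_{\vec\Phi}|^4\ dvol_{\vec\Phi}\qquad\mbox{and}\qquad E_s:=\Area+s\,F\quad.
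\]
By \cite[section 2]{Pig}, where orientability plays no role, $\mathfrak M$ is complete, $\Area$ and $F$ are $C^1$, and
\begin{equation}
\label{growth}
\|D\Area\|+\|DF\|\le C\,(1+\Area+F)\quad.
\end{equation}
The analytic input of this paper is the following result of Rivi\`ere and Pigati--Rivi\`ere \cite{Riv2,PR1}, in the form given in the two main theorems of \cite{Pig}.

\begin{Th}
\label{th-visc}
Let $S$ be connected and oriented, and let $s_i=\sigma_i^4\to0$. Let $\vec\Phi_i$ be smooth immersions of bounded area such that
\[
\|DE_{s_i}(\vec\Phi_i)\|<\sigma_i^5\qquad\mbox{and}\qquad s_i\log(1/s_i)\,F(\vec\Phi_i)\longrightarrow0\quad.
\]
Then a subsequence converges as varifolds to zero or to a minimal surface whose genus is at most that of $S$.\footnote{Integer multiplicities are accounted for by repeating components.}\hfill$\Box$
\end{Th}

We need a version of the resulting minmax theorem for families with fixed boundary values. We write $b_1$ for the first Betti number mod 2.

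\begin{Lm}
\label{lm-minmax}
Let $0<a<b$. Assume that no minimal surface of $\hat M$ of genus at most $b_1(S)$ has its area in $[2a,2b]$. Let $h_0:D^j\to\mathfrak M$ be continuous, with area less than $b$ everywhere and less than $a$ on $\p D^j$. Then $h_0$ is homotopic in $\{\Area<b\}$, relative to $\p D^j$, to a map into $\{\Area<a\}$.\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-minmax}.} We use Struwe's monotonicity trick \cite{Str}. Let $\mathcal A$ be the homotopy class of $h_0$ in $\{\Area<b\}$ relative to $\p D^j$, and let
\[
\beta(s):=\inf_{h\in\mathcal A}\ \max_{D^j}\,E_s\circ h\quad.
\]
The function $\beta$ is non decreasing and continuous at $0$, and $\beta(0)<b$. Assume by contradiction that $\beta(0)\ge a$. Since $\beta'$ is integrable, there are points of differentiability $s\to0$ with $s\log(1/s)\beta'(s)\to0$. Fix one of them, so small that $\beta(s)<b$ and $E_s<a$ on $h_0(\p D^j)$. Put $K:=2(\beta'(s)+b+3)$.

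\medskip

\noindent{\bf Claim.} For every small $\eta>0$, the set $Z:=\{|E_s-\beta(s)|\le\eta,\ F\le K\}$ contains a point where $\|DE_s\|\le\eta$.

\medskip

Otherwise there is a locally Lipschitz pseudo-gradient field $V$ with $\|V\|\le1$ and $DE_s\cdot V\le0$, which satisfies $DE_s\cdot V\le-\eta/2$ on $Z$ and vanishes on $\{E_s\le\beta(s)-2\eta\}$. Its flow is complete and fixes $h_0(\p D^j)$. By (\ref{growth}) there is $\ell>0$ such that $1+\Area+F$ at most doubles in time $\ell$. For $s'>s$ close to $s$, choose $h\in\mathcal A$ with
\[
\max E_{s'}\circ h\le\beta(s)+(\beta'(s)+2)(s'-s)<\min\{b,\beta(s)+\eta\}\quad.
\]
The image of $h$ by the flow at time $\ell$ belongs to $\mathcal A$. Hence some trajectory starting on $h(D^j)$ stays in $\{E_s\ge\beta(s)\}$ up to time $\ell$. At its initial point $(s'-s)F=E_{s'}-E_s\le(\beta'(s)+2)(s'-s)$. The trajectory therefore stays in $Z$, and $E_s$ drops along it by at least $\eta\ell/2$. This is impossible for $s'$ close to $s$, and the claim is proved.

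\medskip

By the claim and the density of smooth maps, there are $s_i=\sigma_i^4\to0$ and smooth immersions $\vec\Phi_i$ with
\[
\|DE_{s_i}(\vec\Phi_i)\|<\sigma_i^5/2\quad,\quad s_i\log(1/s_i)F(\vec\Phi_i)\to0\quad,\quad\Area(\vec\Phi_i)\to\beta(0)\quad.
\]
Lift them to the orientation double cover of $S$, whose components have genus at most $b_1(S)$. Averaging a variation under the deck transformation does not change the derivative of $E_{s_i}$ at the lift and does not increase the norm of the variation. Hence the lifts satisfy $\|DE_{s_i}\|<\sigma_i^5$. Theorem~\ref{th-visc}, applied to each component, gives a minimal surface of area $2\beta(0)\in[2a,2b]$. This is a contradiction.\hfill$\Box$

\subsection{Maps which are constant on given subsets.}

We embed $M^m$ in $\R^Q$ and denote by $\pi$ the nearest point projection. Spaces of Lipschitz maps always carry the $W^{1,4}$ topology, for which the area is continuous.

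\begin{Prop}
\label{pr-compress}
Let $\Sigma$ be a closed surface and let $A_1,\dots,A_r$ be disjoint closed subsets of $\Sigma$. Let $\mathcal L$ be the space of Lipschitz maps $\Sigma\to M^m$ which are constant on each $A_i$, and let $\mathcal L^c:=\mathcal L\cap\{\Area<c\}$. Let $0<a<b$, and assume that no minimal surface of $M^m$ of genus at most $b_1(\Sigma)$ has its area in $[2a,2b]$. Then every map $(D^j,\p D^j)\to(\mathcal L^b,\mathcal L^a)$ is homotopic in $\mathcal L^b$, relative to $\p D^j$, to a map into $\mathcal L^a$.\hfill$\Box$
\end{Prop}
\noindent{\bf Proof of proposition~\ref{pr-compress}.} Let $x\mapsto u_x$ be the given map. As usual, it suffices to find a homotopy of maps of pairs.

\medskip

\noindent{\bf Step 1.} {\it Smoothing.} Among the $W^{1,4}$ maps into $\R^Q$ which are constant on each $A_i$, the smooth maps which are constant near each $A_i$ are dense. Indeed, after subtracting a smooth map we may assume that the constants vanish, and we then truncate near the value $0$ and mollify. We use a partition of unity on $D^j$, a linear homotopy and the projection $\pi$. We may thus assume that $u_x(z)$ is smooth in $(x,z)$, and that every $u_x$ is constant on fixed disjoint neighborhoods $O_i$ of the $A_i$.

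\medskip

\noindent{\bf Step 2.} {\it Removing the constraints.} Choose a smooth compact subsurface $N$ with $\bigcup A_i\subset N\subset\bigcup O_i$, and an outer collar $\p N\times[0,1]\subset\bigcup O_i$ attached along $\p N\times\{0\}$. Let $\Sigma_0$ be the closure of the rest of $\Sigma$, and let $S$ be obtained by capping each circle of $\p\Sigma_0$ with a disc. Then $b_1(S)\le b_1(\Sigma)$. Extending by constants on the discs, we get smooth maps $\bar u_x:S\to M^m$ with the same area as $u_x$.

\medskip

\noindent{\bf Step 3.} {\it Deformation on $S$.} Let $\hat M:=M^m\times\R^4/(R\Z)^4$ with $R\ge1$. Consider a connected minimal surface of $\hat M$. Its torus component is harmonic, so it is either constant or homotopically non trivial. In the second case the surface has diameter at least $R/2$. By the monotonicity formula its area is then at least $cR$, with $c>0$ independent of $R$. Fix $R$ with $cR>2b$. The minimal surfaces of $\hat M$ of area at most $2b$ then project to minimal surfaces of $M^m$ of the same area, so the hypothesis of lemma~\ref{lm-minmax} holds.

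Let $e:S\to\R^4$ be an immersion. For small $\ep>0$ the lemma applies to $h_0(x):=(\bar u_x,\ep e)$. Projecting to $M^m$ does not increase the area. We obtain maps $v_{x,s}:S\to M^m$, $s\in[0,1]$, with $v_{x,0}=\bar u_x$. Their area is less than $b$, and less than $a$ if $s=1$ or $x\in\p D^j$. These conditions are open, so we may take $v$ smooth in all its variables.

\medskip

\noindent{\bf Step 4.} {\it Restoring the constraints.} Let $\psi:S\to S$ be a smooth map which collapses each disc to its center and maps the complement of the discs diffeomorphically onto the complement of the centers. We take $\psi$ equal to the identity outside a small neighborhood of the discs, so that $\bar u_x\circ\psi=\bar u_x$. Define $u_{x,s}:\Sigma\to M^m$ by
\[
u_{x,s}:=v_{x,s}\circ\psi\ \mbox{ on }\Sigma_0\quad,\qquad u_{x,s}:=u_x\ \mbox{ on }N\quad,\qquad u_{x,s}(z,t):=v_{x,ts}(p)\ \mbox{ on the collar,}
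\]
where $p$ is the center of the disc which caps the collar component containing $(z,t)$. This is a continuous family in $\mathcal L$ with $u_{x,0}=u_x$. The differential has rank at most one on the collar and vanishes on $N$. Hence $\Area(u_{x,s})=\Area(v_{x,s})$, and this is the required homotopy.\hfill$\Box$

\section{Sweep-outs by Parametrized Surfaces.}

In this section $(M^m,g)$ is isometrically embedded in $\R^Q$, and $N_r$ is its closed $r$-neighborhood. We fix $\Psi\in\Sweep_k$, defined on $X$, and we put $D:=\dim X$ and $L:=\sup\M(\Psi)$.

\subsection{Localized polyhedral approximation.}

\begin{Lm}
\label{lm-local}
Let $\kappa\ge\sqrt Q$ and $\ep>0$. There exist $\rho\in(0,\ep)$, a triangulation $Y$ of $X$, and polyhedral 2-cycles $T_y$ in $N_\rho$, indexed by the vertices of $Y$, such that
\begin{itemize}
\item[a)] $\M(T_y)\le L+\ep$, and $\|T_y\|(B)\le\ep$ for every ball $B$ of radius $\kappa\rho$;
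\item[b)] $\mathcal F(\pi_\#T_y+\Psi(x))\le\ep$ whenever $x$ and $y$ lie in a common simplex;
\item[c)] for each simplex $C$ of $Y$, the cycles $T_y$, $y\in C$, agree outside a union $Z_C$ of at most $D+1$ closed cubes of side $\rho$ which meet $N_\rho$.\hfill$\Box$
\end{itemize}
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-local}.} We identify $X$ with a union of faces of a cubical grid. Refining the grid gives arbitrarily fine triangulations $X'$ in which each vertex lies in at most $\Lambda$ simplices, with $\Lambda$ fixed. We shall choose, in this order, a large integer $p$, small numbers $\theta$, $\rho$, $\eta$, and then $X'$. Since the mass does not concentrate, we can take $\rho$ such that $\|\Psi(x)\|(B)\le\theta/2$ for all $x$ and all balls of radius $2\kappa\rho$.

We order the vertices of $X'$ and regard simplices as sets of vertices. We write $v\tau$ for $\{v\}\cup\tau$, extended linearly in $\tau$, and we set $\p\{v\}=\emptyset$ and $\p\emptyset=0$.

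\medskip

\noindent{\bf Step 1.} {\it A chain map.} If $X'$ is fine enough, there are polyhedral chains $\phi(\tau)$ in $N_\rho$, of dimension $\dim\tau+2$, with $\phi(\emptyset)=0$ and $\p\phi(\tau)=\phi(\p\tau)$, and with the following properties. If $\dim\tau\ge1$ then $\M(\phi(\tau))\le\eta$. For a vertex $v$, the measure $\mu_v:=\|\phi(v)\|$ has total mass at most $L+\eta$ and gives mass at most $\theta$ to balls of radius $\kappa\rho$. Moreover $\mathcal F(\pi_\#\phi(v)+\Psi(x))\le\eta$ on the star of $v$.

Indeed, $\Psi(v)$ is a flat limit of polyhedral cycles with supports tending to $M^m$ and with converging masses, hence with weakly converging mass measures (\cite{Fle}, \cite[4.2.26]{Fed}). This gives $\phi(v)$. By the deformation theorem, a polyhedral cycle which has small mass, or which bounds a chain of small mass, bounds a nearby polyhedral chain of small mass. We apply this to $\phi(\p\tau)$, by induction on $\dim\tau$.

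\medskip

\noindent{\bf Step 2.} {\it One grid for each vertex.} To each vertex $v$ we assign a translate of the partition of $\R^Q$ into half-open cubes of side $\rho$. Let $G_v$ be the union of its walls. For $\tau=\{w_0<\dots<w_l\}$ and $0\le j\le l$, put
\[
E_j(\tau):=\mathrm{spt}\,\phi(\tau)\cap G_{w_1}\cap\dots\cap G_{w_j}\quad.
\]
If $E$ is a polyhedron of dimension at most $d$, the average of $\mathcal H^{d-1}(E\cap G_v)$ over all translates is at most $Q\rho^{-1}\mathcal H^d(E)$, by the coarea inequality. We choose the translates in the order of the vertices. Each choice concerns at most $\Lambda$ simplices, so Markov's inequality lets us arrange that
\begin{equation}
\label{slices}
\mathcal H^{l+2-j}(E_j(\tau))\le\big((\Lambda+1)Q/\rho\big)^j\,\eta\qquad\mbox{whenever }l\ge1\quad.
\end{equation}

\noindent{\bf Step 3.} {\it Labels.} We label the cubes of the grid of $v$ which meet $N_\rho$ by distinct numbers in $(0,1)$. This defines a function $\xi_v$ on $N_\rho$. We claim that the labels can be chosen so that, for every simplex $\sigma$, every $w\in\sigma$ and every product of intervals $P\subset[0,1]^\sigma$,
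\begin{equation}
\label{boxes}
\mu_w\big(\{(\xi_v)_{v\in\sigma}\in P\}\big)\le|P|\,(L+\eta)+C(D,L)/p\quad.
\end{equation}
Call an interval {\it special} if its endpoints lie in $p^{-1}\Z$. We proceed again in the order of the vertices. At the vertex $v$, consider all the measures
\[
\nu=\mu_w\res\{\xi_{v'}\in I_{v'}\mbox{ for all }v'\in\tau\}\quad,
\]
where $\tau$ consists of vertices preceding $v$, the set $\tau\cup\{v,w\}$ is a simplex, and the $I_{v'}$ are special. Their number is bounded in terms of $\Lambda$, $D$ and $p$, and each gives mass at most $\theta$ to a cube. Draw the labels $\xi_v$ independently and uniformly. Then $\nu(\{\xi_v\in I\})$ has mean $|I|\,\nu(\R^Q)$ and variance at most $\theta(L+1)$. If $\theta$ is small, Chebyshev's inequality gives labels for which all the deviations from the mean, with $I$ special, are at most $1/p$. Iterating over the vertices of $\sigma$ proves (\ref{boxes}) for products of special intervals. The general case follows by enlarging $P$.

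\medskip

\noindent{\bf Step 4.} {\it Cutting and pasting.} Let $t_v(x)$ be the barycentric coordinates of $x\in X'$, and let $s_v(x):=\min\{1,(D+1)t_v(x)\}$. Let $S_v(x)$ be the union of the cubes of the grid of $v$ with label at most $s_v(x)$. Choose a simplex $\sigma=\{v_0<\dots<v_n\}$ containing $x$, and write $S_i:=S_{v_i}(x)$. For $\tau\subset\{v_{i+1},\dots,v_n\}$, possibly empty, define polyhedral chains by $F_0(\tau):=\phi(v_0\tau)$ and
\begin{equation}
\label{rec1}
F_i(\tau):=F_{i-1}(\tau)+\p\big(F_{i-1}(v_i\tau)\res S_i\big)+F_{i-1}(v_i\,\p\tau)\res S_i\quad.
\end{equation}
Induction on $i$ gives $\p F_i(\tau)=\phi(\tau)+F_i(\p\tau)$. In particular $T_x:=F_n(\emptyset)$ is a 2-cycle. Put $\p_iR:=\p(R\res S_i)+(\p R)\res S_i$. This chain is supported in $\mathrm{spt}\,R\cap G_{v_i}$, and (\ref{rec1}) becomes
\begin{equation}
\label{rec2}
F_i(\tau)=F_{i-1}(\tau)\res(\R^Q\setminus S_i)+\phi(v_i\tau)\res S_i+\p_iF_{i-1}(v_i\tau)\quad.
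\end{equation}
If $s_{v_i}(x)=0$ then $F_i(\tau)=F_{i-1}(\tau)$. If $s_{v_i}(x)=1$ then $F_i(\tau)=\phi(v_i\tau)$, and this happens for at least one $i$. Hence $T_x$ does not depend on the choice of $\sigma$.

Let $Y$ be a subdivision of $X'$ so fine that, on each simplex of $Y$, each $S_v(x)$ changes by at most one cube. The operations in (\ref{rec1}) are local, and this proves c).

\medskip

\noindent{\bf Step 5.} {\it Estimates.} By (\ref{rec2}) and induction, $F_i(\tau)$ is supported in the union of the sets $E_j(\{w_0,\dots,w_j\}\cup\tau)$ with $w_0<\dots<w_j\le v_i$ in $\sigma$. The mass of a polyhedral chain mod 2 is the measure of its support. Hence (\ref{slices}) and (\ref{rec2}) give
\[
T_x=\sum_{i=0}^n\phi(v_i)\res U_i+R\quad,\qquad\M(R)\le C\eta\rho^{-D}\quad,
\]
where $U_i:=S_i\setminus\bigcup_{l>i}S_l$ for $i\ge1$ and $U_0:=\R^Q\setminus\bigcup_{l>0}S_l$. On $N_\rho$ the $U_i$ are the preimages by $(\xi_v)_{v\in\sigma}$ of products of intervals which partition $[0,1]^\sigma$. So (\ref{boxes}) yields
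\[
\M(T_x)\le L+\eta+C/p+C\eta\rho^{-D}\quad,\qquad\|T_x\|(B)\le(D+1)\theta+C\eta\rho^{-D}
\]
for balls $B$ of radius $\kappa\rho$. Finally, by (\ref{rec1}), $T_x+\phi(v_0)$ is the boundary of $\sum_{i\ge1}F_{i-1}(v_i)\res S_i$, whose mass is at most $C\eta\rho^{-D}$ by (\ref{slices}). With the announced order of the constants, a) and b) follow.\hfill$\Box$

\subsection{From polyhedral cycles to maps.}

We apply lemma~\ref{lm-local} with a small $\ep$ and with a constant $\kappa=\kappa(D,Q)$ specified below.

\medskip

\noindent{\it The surfaces.} Choose a finite simplicial complex $\mathcal K$ in $N_\rho$, with triangles of diameter at most $\rho$, in which every $T_y$ is a sum of triangles. Order these triangles once and for all. Each edge lies in an even number of triangles of $T_y$, and we glue them along this edge in consecutive pairs. The disjoint union of the triangles of $T_y$ becomes in this way a closed surface $\Sigma_y$, which we equip with a compatible smooth structure. The gluing along an edge depends only on the set of triangles of $T_y$ containing it.

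\medskip

\noindent{\it The balls.} To each simplex $C$ of $Y$ we assign a finite family $\mathcal B(C)$ of closed balls whose doubles are disjoint. For a vertex the family is empty. For $\dim C\ge1$ we require that each of the following sets lie in one ball of $\mathcal B(C)$:
\begin{itemize}
\item the $\rho$-neighborhood of each cube of $Z_C$;
\item the $\rho$-neighborhood of $2B'$, for each proper face $C'$ of $C$ and each $B'\in\mathcal B(C')$.
\end{itemize}
To construct $\mathcal B(C)$, enclose each of these sets in a ball. As long as two balls of radii $r_1$, $r_2$ have intersecting doubles, replace them by a ball of radius at most $2(r_1+r_2)$ containing both. By induction on $\dim C$, there is $\kappa=\kappa(D,Q)$ such that each $\mathcal B(C)$ has at most $\kappa$ balls, whose doubles have radius at most $\kappa\rho$. These doubles lie in $N_{3\kappa\rho}$.

\medskip

\noindent{\it The spaces of maps.} Let $\LL$ be the space of Lipschitz maps from the disjoint union of all the triangles of $\mathcal K$ into $M^m$. For a simplex $C$ of $Y$ and a vertex $y\in C$, let $\LL(C)$ be the set of $u\in\LL$ such that
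\begin{itemize}
\item[1)] $u$ is constant on each triangle which is not in $T_y$;
\item[2)] on the triangles of $T_y$, $u$ defines a continuous map of $\Sigma_y$;
\item[3)] for each $B\in\mathcal B(C)$, $u$ takes one single value on all the triangles contained in $B$.
\end{itemize}
This set does not depend on $y\in C$. Indeed, conditions 1) and 2) for two vertices of $C$ differ only at triangles and edges which meet $Z_C$. Such a triangle lies in a ball of $\mathcal B(C)$, and all the triangles containing such an edge lie in one ball. There, 1) and 2) follow from 3). Since the balls are nested, we also have
\begin{equation}
\label{nested}
C'\subset C\quad\Longrightarrow\quad\LL(C)\subset\LL(C')\quad.
\end{equation}
A simplex $\tau$ of the barycentric subdivision of $Y$ corresponds to a chain of faces $C_0\subset\dots\subset C_n$. We put $\LL_\tau:=\LL(C_0)$. By (\ref{nested}), $\LL_{\tau'}\subset\LL_\tau$ whenever $\tau'\subset\tau$. We call a continuous map $v:X\to\LL$ {\it admissible} if $v(\tau)\subset\LL_\tau$ for every $\tau$.

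For $u\in\LL$, let $\mu_u$ be the push forward of its area measure and let $[u]$ be the sum of the push forwards of the triangles. Then $\|[u]\|\le\mu_u$. If $u\in\LL(C)$ then $[u]=u_\#\Sigma_y$ is a cycle. For nearby $u,u'\in\LL(C)$ the homotopy formula gives
\[
\mathcal F([u]+[u'])\le C\,\|u-u'\|_{L^\infty}\big(\|du\|^2_{L^2}+\|du'\|^2_{L^2}\big)\quad.
\]
The measure $\mu_u$ has no atoms and depends continuously on $u$. Consequently, if $v$ is admissible, $x\mapsto[v(x)]$ is a continuous family of cycles with bounded mass and no concentration of mass.

\begin{Prop}
\label{pr-param}
There is an admissible map $u$ such that, for all $x\in X$,
\[
\Area(u(x))\le L+C\ep\qquad\mbox{and}\qquad\mathcal F([u(x)]+\Psi(x))\le C\ep\quad,
\]
where $C$ does not depend on $\ep$. If $\ep$ is small, $[u]$ is homotopic to $\Psi$ and belongs to $\Sweep_k$.\hfill$\Box$
\end{Prop}
\noindent{\bf Proof of proposition~\ref{pr-param}.} We construct maps $\tilde u(x)$ with values in $N_{3\kappa\rho}$, and we then put $u(x):=\pi\circ\tilde u(x)$. Conditions 1)--3) make sense for such maps and are preserved by composition on the left.

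Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ near $[2,\infty)$. For $s\in[0,1]$, let $R^C_s:\R^Q\to\R^Q$ be the identity outside the doubles of the balls of $\mathcal B(C)$. On the double of $B=B_r(z_B)\in\mathcal B(C)$, let
\[
R^C_s(z):=z_B+\big(1-s+s\,\chi(|z-z_B|/r)\big)(z-z_B)\quad.
\]
These maps are smooth, with a universal Lipschitz constant. They send $2B$ into itself, $R^C_0$ is the identity, and $R_1^C(B)=\{z_B\}$.

At a vertex $y$, let $\tilde u(y)$ be the inclusion on the triangles of $T_y$, and let it map every other triangle to its barycenter. Assume that $\tilde u$ is defined on $\p C$, and let $x_C$ be the barycenter of $C$. We set
\[
\tilde u\big((1-s)x+s\,x_C\big):=R^C_s\circ\tilde u(x)\qquad\mbox{for }x\in\p C\quad.
\]
We have to check that $R_1^C\circ\tilde u(x)$ does not depend on $x\in\p C$. By induction, $\tilde u(x)$ is obtained from some $\tilde u(y)$, $y\in C$, by composing with maps $R^{C'}_{s'}$ attached to proper faces $C'$. Let $\Delta$ be a triangle. If $\Delta$ meets neither $Z_C$ nor any of the balls $2B'$ of the proper faces, then $\tilde u(x)|_\Delta=\tilde u(y)|_\Delta$, and this is the same map for all $y\in C$. Otherwise $\Delta$ lies in some $B\in\mathcal B(C)$. Each $2B'$ is contained in $B$ or disjoint from it, so every $R^{C'}_{s'}$ maps $B$ into itself. Thus $\tilde u(x)(\Delta)\subset B$, and $R_1^C\circ\tilde u(x)$ is equal to $z_B$ on $\Delta$.

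The last argument applies to every triangle contained in a ball of $\mathcal B(C)$. Hence $\tilde u(x_C)$ satisfies 1)--3) for $C$. On the simplex given by $C_0\subset\dots\subset C_n$, every $\tilde u(x)$ is obtained from $\tilde u(x_{C_0})$ by composition on the left. So $u$ is admissible.

Finally, for $x\in C$ we have $\tilde u(x)=H\circ\tilde u(y)$, where $y\in C$ and $H$ is a composition of at most $D$ maps $R^{C'}_{s'}$. The map $H$ has a Lipschitz constant bounded in terms of $D$, and it is the identity outside at most $\kappa$ balls of radius $\kappa\rho$. By a) in lemma~\ref{lm-local},
\[
\Area(\tilde u(x))\le\M(T_y)+C\ep\qquad\mbox{and}\qquad\M(H_\#T_y+T_y)\le C\ep\quad.
\]
Since $|d\pi|\le1+C\ep$ on $N_{3\kappa\rho}$, the two estimates follow from a) and b). The last assertion follows from (F1).\hfill$\Box$

\subsection{Realization of the widths.}

\noindent{\bf Proof of theorem~\ref{th-main}.} Choose $\Psi\in\Sweep_k$ almost optimal for $g$. Proposition~\ref{pr-param} gives an admissible map $u$ with $[u]\in\Sweep_k$ and $\max\Area_g(u)\le\om_k(g)+\ep$. Let $\mathcal H$ be the class of maps homotopic to $u$ through admissible maps, and define
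\[
W(g'):=\inf_{v\in\mathcal H}\ \max_{x\in X}\Area_{g'}(v(x))\quad,\qquad\gamma:=\max_y\,b_1(\Sigma_y)\quad.
\]
For $v\in\mathcal H$ we have $[v]\in\Sweep_k$, which gives i). Property ii) is clear.

Assume that iii) fails for some $g'$, and measure areas with $g'$. By lemma~\ref{lm-vanish}, $W(g')>0$. By proposition~\ref{pr-compact} there are $0<a<W(g')<b$ such that no minimal surface of genus at most $\gamma$ has its area in $[2a,2b]$.

Let $C$ be a simplex of $Y$ and $y\in C$. For $B\in\mathcal B(C)$, let $A_B\subset\Sigma_y$ be the union of the triangles of $T_y$ contained in $B$. These are disjoint closed sets. An element of $\LL(C)$ consists of a Lipschitz map of $\Sigma_y$ which is constant on each $A_B$, together with a fixed number of free points of $M^m$, which carry no area. So the conclusion of proposition~\ref{pr-compress} holds for every $\LL_\tau$.

Take $v\in\mathcal H$ with area less than $b$. We construct, by induction on the simplices of the barycentric subdivision, a homotopy of $v$ which maps $\tau\times[0,1]$ into $\LL_\tau\cap\{\Area<b\}$ and ends in $\{\Area<a\}$. When we reach $\tau$, the homotopy is already defined on the disc $(\tau\times\{0\})\cup(\p\tau\times[0,1])$. It takes values there in $\LL_\tau$, since $\LL_{\tau'}\subset\LL_\tau$ for the faces $\tau'$. On the boundary $\p\tau\times\{1\}$ of this disc the area is less than $a$. Proposition~\ref{pr-compress} therefore provides the extension to $\tau\times[0,1]$. We end with an element of $\mathcal H$ of area less than $a$. This contradicts $a<W(g')$, and theorem~\ref{th-main} is proved.\hfill$\Box$

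\section{Number and Distribution of the Minimal Surfaces.}

Given a metric $g$ and $f\in C^\infty(M^m)$, we write $g_t:=e^{tf}g$.

\subsection{A gap inequality.}

\begin{Lm}
\label{lm-gap}
Let $f\ge0$, $f\not\equiv0$. There is $\delta>0$ such that for all $k\ge1$ and all $t>0$
\[
\om_{k+1}(g_t)\ge\om_k(g)+\delta\,t\quad.
\]
\hfill$\Box$
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-gap}.} Choose a ball $B$ on which $f\ge c>0$, and let $\delta:=c\,\delta_B/2$, with $\delta_B$ from lemma~\ref{lm-vanish}. By proposition~\ref{pr-param} there is an admissible map $u$ with $[u]\in\Sweep_{k+1}$ whose maximal $g_t$-area is arbitrarily close to $\om_{k+1}(g_t)$. The function $I(x):=\int f\,d\mu_{u(x)}$, computed with $g$, is continuous. After a subdivision, $X$ is the union of two subcomplexes $X_1\subset\{I<2\delta\}$ and $X_2\subset\{I>\delta\}$.

By lemma~\ref{lm-vanish}, $[u]^*\la$ vanishes on $X_1$. Since $[u]^*\la^{k+1}\ne0$, the class $[u]^*\la^k$ does not vanish on $X_2$. So there is $x\in X_2$ with $\Area_g(u(x))\ge\om_k(g)$. At this point
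\[
\Area_{g_t}(u(x))\ge\Area_g(u(x))+t\,I(x)\ge\om_k(g)+\delta\,t\quad.
\]
\hfill$\Box$

\subsection{Arbitrary metrics.}

\noindent{\bf Proof of theorem~\ref{th-two}.} Assume that the connected minimal surfaces have only finitely many images, and let $K$ be their union. By unique continuation, a connected minimal surface covers its image with almost everywhere constant multiplicity \cite{GOR}. The set $\Gamma$ of areas of minimal surfaces is thus contained in a finitely generated semigroup of positive numbers. In particular it is closed and discrete. Theorem~\ref{th-main} then shows that $2\om_k(g)\in\Gamma$, and that $W(g)=\om_k(g)$ if $\ep$ is small.

Take such a function $W$ at the level $k+1$. Since $K$ is closed and nowhere dense, we can choose $f\ge0$, $f\not\equiv0$, with support disjoint from $K$. Let $S_t$ be a $g_t$-minimal surface of genus at most $\gamma$ and of area $2W(g_t)$. By proposition~\ref{pr-compact}, every limit of the area measures of $S_t$ as $t\to0$ is supported in $K$. By the monotonicity formula, $S_t$ avoids the support of $f$ for small $t$. It is then $g$-minimal, and $2W(g_t)\in\Gamma$. Since $W$ is continuous, $W(g_t)=W(g)$ for small $t>0$. Lemma~\ref{lm-gap} gives
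\[
\om_{k+1}(g)=W(g_t)\ge\om_{k+1}(g_t)>\om_k(g)\quad.
\]
If the areas of all connected minimal surfaces had rational ratios, $\Gamma$ would be contained in $\alpha\Z$ for some $\alpha>0$. We would get $2\om_k(g)\ge k\alpha$, which contradicts (F2). Two connected minimal surfaces whose areas have an irrational ratio are geometrically distinct.\hfill$\Box$

\subsection{Generic metrics.}

\begin{Prop}
\label{pr-open}
Let $f\in C^\infty(M^m)$ and $\tau>0$, and assume that $\om_k(g_\tau)>\om_k(g)$. Then there is $t\in(0,\tau)$ such that every metric in a $C^\infty$ neighborhood of $g_t$ has a minimal surface $S$ with
\[
\int_Sf>0\qquad\mbox{and}\qquad\Area(S)\le5\,e^{\tau\|f\|_\infty}\,\om_k(g)\quad.
\]
\hfill$\Box$
\end{Prop}
\noindent{\bf Proof of proposition~\ref{pr-open}.} Take $W$ from theorem~\ref{th-main} with $W(g)<\min\{\om_k(g_\tau),2\om_k(g)\}$. The function $w(t):=2W(g_t)$ is Lipschitz on $[0,\tau]$, and $w(\tau)>w(0)$. So $w'>0$ on a set of positive measure. By proposition~\ref{pr-sard} of the appendix, there is $t\in(0,\tau)$ such that {\it every} $g_t$-minimal surface of area $w(t)$ satisfies $\int_Sf=w'(t)>0$.

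For $g'$ near $g_t$, let $S$ be the surface given by theorem~\ref{th-main} iii). Its area is bounded as stated, by ii). Suppose that $\int_Sf\le0$ along a sequence $g'\to g_t$. Proposition~\ref{pr-compact} then produces a $g_t$-minimal surface of area $w(t)$ with $\int_Sf\le0$, a contradiction.\hfill$\Box$

\medskip

We deduce a quantitative closing lemma, valid at every metric.

\begin{Th}
\label{th-closing}
Let $f\ge0$, $f\not\equiv0$. There is $C=C(g,f)$ with the following property. For each $\tau\in(0,1]$ there is $t\in(0,\tau)$ such that every metric close enough to $g_t$ has a minimal surface which meets $\{f>0\}$ and has area at most $C\tau^{-(m-2)/2}$.\hfill$\Box$
\end{Th}
\noindent{\bf Proof of theorem~\ref{th-closing}.} We have $\om_k(g_\tau)\ge\om_k(g)$ for all $k$. If equality holds for all $k\le n$, lemma~\ref{lm-gap} and (F2) give
\[
(n-1)\,\delta\,\tau\le\om_n(g)\le C\,n^{(m-2)/m}\quad,
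\]
and hence $n\le C\tau^{-m/2}$. So the inequality is strict for some $k\le C\tau^{-m/2}$. For this $k$ we have $\om_k(g)\le C\tau^{-(m-2)/2}$, and we apply proposition~\ref{pr-open}.\hfill$\Box$

\medskip

\noindent{\bf Proof of theorem~\ref{th-generic}.} For $f\in C^\infty(M^m)$, let $\mathcal G_f$ be the interior in $\mathcal R$ of the set of metrics which have a minimal surface with $\int_Sf>0$. Observe that $g_t\in\mathcal R$ whenever $g\in\mathcal R$.

If $f\ge0$ and $f\not\equiv0$, then $\mathcal G_f$ is dense by theorem~\ref{th-closing}. Choosing one such $f$ supported in each element of a countable basis of open sets proves i).

For general $f$, let $\mathcal O_f$ be the open set of $g\in\mathcal R$ with $\int f\,dvol_g>0$. If $g\in\mathcal O_f$ and $\tau>0$ is small, then $\mathrm{Vol}(M^m,g_\tau)>\mathrm{Vol}(M^m,g)$. By (F3), $\om_k(g_\tau)>\om_k(g)$ for large $k$. Proposition~\ref{pr-open} shows that $\mathcal O_f\setminus\mathcal G_f$ is nowhere dense. Let $g$ avoid these sets for all $f$ in a countable family of smooth functions dense in $C^0(M^m)$. This is a residual condition.

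Let $\mathcal P$ be the weak closure of the set of normalized area measures of $g$-minimal surfaces. It is convex, since we may take disjoint unions with repetitions. Suppose that the normalized volume is not in $\mathcal P$. By the Hahn--Banach theorem there is a function $f$, which we may take in our countable family, such that
\[
\int f\ dvol_g>0>\sup_{\mu\in\mathcal P}\int f\,d\mu\quad.
\]
Then $g\in\mathcal O_f\setminus\mathcal G_f$, a contradiction. This proves ii).\hfill$\Box$

\subsection{Towards infinitely many minimal surfaces for every metric.}

We have not been able to remove the genericity assumption from the existence of infinitely many minimal surfaces. Strict monotonicity and sub-linear growth of the widths do not suffice, because the positive integer combinations of two incommensurable areas already form a sequence with both properties.

\begin{Con}
Does every closed Riemannian manifold of dimension $m\ge4$ contain infinitely many geometrically distinct minimal surfaces?\hfill$\Box$
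\end{Con}

\appendix
\section{Appendix}

The following statement replaces the use of bumpy metrics. Its proof adapts the decomposition of critical sets due to A.~P.~Morse \cite{Mor}.

\begin{Prop}
\label{pr-sard}
Let $(g_t)$ be a smooth family of metrics, with $t$ in an open interval, and let $w$ be a Lipschitz function of $t$. For almost every $t$, every $g_t$-minimal surface $S$ with $\Area_{g_t}(S)=w(t)$ satisfies
\[
\frac d{d\tau}\Big|_{\tau=t}\Area_{g_\tau}(S)=w'(t)\quad.
\]
\hfill$\Box$
\end{Prop}
\noindent{\bf Proof of proposition~\ref{pr-sard}.}

\noindent{\bf Step 1.} {\it Reduction to finite dimension.} By Teichm\"uller theory, every closed Riemann surface is isomorphic to a member of one of countably many smooth finite-dimensional families of complex structures $(j_z)$ on fixed surfaces. Fix one of these families. The equation for a harmonic map $u\in W^{4,2}$ from $j_z$ to $g_t$ depends smoothly on $(t,z,u)$, and its linearization in $u$ is Fredholm. By the Lyapunov--Schmidt reduction, the solutions near a given one belong to a smooth family $(t,z,u(t,z,\zeta))$, with $\zeta$ in a finite-dimensional ball. By separability, countably many such families contain all the solutions.

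In one of them, put $y=(z,\zeta)$ and let $F(t,y)$ be the Dirichlet energy, a smooth function. At a weakly conformal harmonic map the energy is stationary with respect to both the map and the complex structure. At such a point $\p_yF=0$, $F$ is the area, and $\p_tF$ is the derivative of the area with respect to the metric. It is therefore enough to prove that the following set is null:
\[
E:=\{t\ ;\ w'(t)\mbox{ exists and, for some }y,\ \ \p_yF=0,\ F=w(t),\ \p_tF\ne w'(t)\}\quad.
\]

\noindent{\bf Step 2.} {\it Decomposition of $Z:=\{\p_yF=0\}$.} We claim that $Z$ is a countable union of sets $Z_l$, each contained in a smooth submanifold $N_l$ such that the restriction of $\p_yF$ to $N_l$ vanishes to infinite order at every point of $Z_l$. Let $N$ be a submanifold. A point of $Z\cap N$ where this restriction vanishes only to finite order lies in the regular zero set of one of its partial derivatives. Such points are thus covered by countably many hypersurfaces of $N$. The claim follows by induction on $\dim N$.

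By Sard's theorem the critical values of $t|_{N_l}$ form a null set. Discarding them and subdividing, we may assume that $N_l$ is a compact box of some dimension $d$, in a chart whose first coordinate is $t$. On $N_l$ we have $dF=\p_tF\,dt+\p_yF\cdot dy$. Let $P,P'\in Z_l$ be at distance at most $\delta$, with first coordinates $t,t'$. Integration along the segment between them gives, with uniform constants,
\begin{equation}
\label{taylor}
|F(P')-F(P)-\p_tF(P)(t'-t)|\le C\delta\,|t'-t|+C\delta^{d+1}\quad.
\end{equation}

\noindent{\bf Step 3.} {\it Conclusion.} Assume that $E$ has positive outer measure. There are then $l$, $\eta>0$ and a set $E'\subset E$ of positive outer measure with the following property. Each $t\in E'$ is the first coordinate of a point $P(t)\in Z_l$ with $F(P(t))=w(t)$, and
\[
|w(t')-w(t)-\p_tF(P(t))(t'-t)|\ge\eta\,|t'-t|\qquad\mbox{whenever }|t'-t|\le\eta\quad.
\]
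Cover $N_l$ by $O(\delta^{-d})$ cubes of diameter $\delta<\eta$. One of them contains $P(t)$ for a set of $t$ of outer measure at least $2c\,\delta^d$, with $c>0$ independent of $\delta$. It thus contains two points $P(t)$, $P(t')$ with $c\,\delta^d\le|t'-t|\le\delta$. Now (\ref{taylor}) gives $\eta\le C\delta$, which is false for small $\delta$.\hfill$\Box$

\begin{thebibliography}{MNS}
\bibitem[Alm]{Alm} F.~J.~Almgren, {\it The homotopy groups of the integral cycle groups}, Topology 1 (1962).
\bibitem[CT]{CT} J.~Chen, G.~Tian, {\it Compactification of moduli space of harmonic mappings}, Comment. Math. Helv. 74 (1999).
\bibitem[CZ]{CZ} D.~R.~Cheng, X.~Zhou, {\it Existence of classical minimal surfaces in 4 and 5-manifolds}, arXiv:2606.24754.
\bibitem[Fed]{Fed} H.~Federer, {\it Geometric Measure Theory}, Springer (1969).
\bibitem[Fle]{Fle} W.~H.~Fleming, {\it Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. 121 (1966).
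\bibitem[Gro]{Gro} M.~Gromov, {\it Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. 13 (2003).
\bibitem[GOR]{GOR} R.~Gulliver, R.~Osserman, H.~Royden, {\it A theory of branched immersions of surfaces}, Amer. J. Math. 95 (1973).
\bibitem[Gut]{Gut} L.~Guth, {\it Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).
\bibitem[GL]{GL} L.~Guth, Y.~Liokumovich, {\it Parametric inequalities and Weyl law for the volume spectrum}, arXiv:2202.11805.
\bibitem[Hut]{Hut} M.~Hutchings, {\it Elementary spectral invariants and three-dimensional Reeb dynamics}, arXiv:2605.12958.
\bibitem[IMN]{IMN} K.~Irie, F.~C.~Marques, A.~Neves, {\it Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018).
\bibitem[LMN]{LMN} Y.~Liokumovich, F.~C.~Marques, A.~Neves, {\it Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).
\bibitem[LS]{LS} Y.~Liokumovich, B.~Staffa, {\it Generic density of geodesic nets}, arXiv:2107.12340.
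\bibitem[MN]{MN} F.~C.~Marques, A.~Neves, {\it Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).
\bibitem[MNS]{MNS} F.~C.~Marques, A.~Neves, A.~Song, {\it Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. 216 (2019).
\bibitem[Mor]{Mor} A.~P.~Morse, {\it The behavior of a function on its critical set}, Ann. of Math. 40 (1939).
\bibitem[Pig]{Pig} A.~Pigati, {\it The viscosity method for min-max free boundary minimal surfaces}, Arch. Ration. Mech. Anal. 244 (2022), arXiv:2007.06004.
\bibitem[PR1]{PR1} A.~Pigati, T.~Rivi\`ere, {\it The regularity of parametrized integer stationary varifolds in two dimensions}, Comm. Pure Appl. Math. 73 (2020).
\bibitem[PR2]{PR2} A.~Pigati, T.~Rivi\`ere, {\it A proof of the multiplicity one conjecture for min-max minimal surfaces in arbitrary codimension}, Duke Math. J. 169 (2020).
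\bibitem[Riv1]{Riv1} T.~Rivi\`ere, {\it Minmax hierarchies and minimal surfaces in manifolds}, arXiv:1705.09848.
\bibitem[Riv2]{Riv2} T.~Rivi\`ere, {\it A viscosity method in the min-max theory of minimal surfaces}, Publ. Math. IH\'ES 126 (2017).
\bibitem[Riv3]{Riv3} T.~Rivi\`ere, {\it Lower semi-continuity of the index in the viscosity method for minimal surfaces}, arXiv:1808.00426.
\bibitem[SU]{SU} J.~Sacks, K.~Uhlenbeck, {\it The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).
\bibitem[SY]{SY} R.~Schoen, S.-T.~Yau, {\it Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979).
\bibitem[So1]{So1} A.~Song, {\it Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023).
\bibitem[So2]{So2} A.~Song, {\it A dichotomy for minimal hypersurfaces in manifolds thick at infinity}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
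\bibitem[Str]{Str} M.~Struwe, {\it The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988).
\bibitem[Wu]{Wu} X.~Wu, {\it Weyl law for the $p$-width of $k$-cycles}, arXiv:2612.08553.
\bibitem[Zhu]{Zhu} M.~Zhu, {\it Harmonic maps from degenerating Riemann surfaces}, Math. Z. 264 (2010).
\end{thebibliography}

\end{document}
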